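\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\title[Hairy graphs, double shuffle and top weight cohomology]{Hairy graphs, double shuffle equations and the top weight cohomology of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\ls}{\mathfrak{ls}}
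\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The top weight cohomology of the moduli space of curves $\M_{g,n}$ is computed by graph complexes with coefficients given by the higher Hochschild homology of a wedge of $g$ circles. It vanishes outside the degrees $3g-3+n,\ldots,4g-4+n$. We prove that, for every $g\geq2$ and $n\geq\binom{g+1}{2}+4$, it is non-zero in each of these degrees, with factorial growth in $n$. In the last degree, which is the virtual cohomological dimension, $n\geq 2g+3$ suffices.

We also show that hairy graph cohomology has the largest possible order of growth in every loop order $g\geq 2$ and every possible degree. Its part of lowest degree embeds as a Lie subalgebra of the linearized double shuffle Lie algebra and is, in each weight, at least as large as the Grothendieck--Teichm\"uller Lie algebra.
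\end{abstract}

\maketitle

\section{Introduction}

This paper studies the cohomology of the commutative graph complex with coefficients in the representations of $\mathrm{Out}(F_g)$ that arise from higher Hochschild homology.

A functor on non-empty finite sets provides coefficients for the higher Hochschild homology of unpointed spaces. On a wedge of $g$ circles, this homology is a representation of $\mathrm{Out}(F_g)$. Powell and Vespa \cite{PV1,PV2} study these functors and representations, motivated by the observation of Turchin and Willwacher \cite{TW} that they govern hairy graph homology. Hairy graphs in turn compute the rational homotopy of spaces of long embeddings \cite{FTW} and, when the hairs are labelled, the top weight cohomology of $\M_{g,n}$ \cite{CGP}. We determine the degrees in which this cohomology is non-zero, in all genera, once the number of hairs is large.

Our principal result is:

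\begin{THM}[Theorem \ref{thm:main}]\label{THM:main}
Let $g\geq2$ and $n\geq n_0:=\binom{g+1}{2}+4$. Then
\[
\mathrm{Gr}^W_{6g-6+2n}H^i(\M_{g,n};\Q)\neq0
\quad\Longleftrightarrow\quad
3g-3+n\leq i\leq 4g-4+n .
\]
In each of these degrees the dimension lies between $(n-n_0)!$ and $c_g\,(n+g)!$, where $c_g$ depends only on $g$.
\end{THM}

For $n\geq1$, the degree $4g-4+n$ is the virtual cohomological dimension of the mapping class group \cite{H}. For $n\leq 1$, the rational cohomology vanishes in the virtual cohomological dimension \cite{CFP,MSS}. A number of marked points that is linear in $g$ is enough to change this:

\begin{THM}[Theorem \ref{thm:vcd}]\label{THM:vcd}
For $g\geq2$ and $n\geq2g+3$, the top weight quotient of $H^{4g-4+n}(\M_{g,n};\Q)$ has dimension at least $(n-2)!/(2g+1)!$.
\end{THM}

The vanishing in Theorem \ref{THM:main} is known \cite{CGP}; the content is the non-vanishing. In genus two, Gadish and Hainaut \cite{GH} obtained factorial lower bounds in both degrees. In genus three there are calculations for small $n$ \cite{BCGY}; see also \cite{CW} for a recent approach through functors on finite sets. In general genus the equivariant Euler characteristic is known \cite{CFGP}, but this does not locate classes in any given degree. To our knowledge, neither theorem was known for general $g$.

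Both theorems are deduced from results on graphs with unlabelled hairs. For a representation $M$ of $\mathrm{Out}(F_g)$, write $H^e_g(M)$ for the cohomology of the complex of graphs of genus $g$ with coefficients in $M$, where $e$ is the number of edges. For $\eps\in\{0,1\}$, set
\[
S^k_\eps:=\mathrm{Sym}^kH^1(F_g;\Q)\otimes\big(\det H^1(F_g;\Q)\big)^{\otimes\eps},
\qquad S^k:=S^k_0 .
\]
Up to duality and regrading, the groups $H_g^*(S^k_\eps)$ make up the $g$-loop part of the hairy graph homology for long embeddings of even codimension in $\R^d$, where $d\equiv\eps \bmod 2$ \cite{TW}.

\begin{THM}[Theorems \ref{thm:lowest} and \ref{thm:growth}]\label{THM:growth}
Let $g\geq2$. The group $H^e_g(S^k_\eps)$ vanishes unless $2g-1\leq e\leq3g-3$. For every $e$ in this range, there are constants $c,C>0$ such that
\[
c\,k^{g-1}\leq\dim H^e_g(S^k_\eps)\leq C\,k^{g-1}
\]
for all sufficiently large $k\equiv e+1+\eps g \bmod 2$.
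\end{THM}

The two-loop part was calculated in \cite{CCTW}, and infinite families of classes were obtained from spectral sequences in \cite{KWZ}. The case $\eps=1$, $e=3g-3$ is that of Jacobi diagrams, where the lower bound comes from the classical planar weight systems \cite{BN}.

The lowest degree has an arithmetic description. Put $\h_{g,k}:=H_g^{2g-1}(S^k)$ for $g\geq 2$. Let $\ls=\bigoplus\ls_{g,k}$ be the linearized double shuffle Lie algebra of the theory of multiple zeta values \cite{G2,IKZ,B2}, where $\ls_{g,k}$ has depth $g$ and weight $g+k$, and put $\h_{1,k}:=\ls_{1,k}$. Let $\grt_w$ be the part of weight $w$ of the Grothendieck--Teichm\"uller Lie algebra.

\begin{THM}[Theorem \ref{thm:ls}]\label{THM:ls}
There are explicit injections $\h_{g,k}\hookrightarrow\ls_{g,k}$ whose images form a Lie subalgebra of $\ls$. They are isomorphisms for $g\leq3$ and, for every $w\geq3$,
\[
\dim\grt_w\ \leq\sum_{g+k=w}\dim\h_{g,k}\ \leq\sum_{g+k=w}\dim\ls_{g,k}.
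\]
\end{THM}

It is conjectured that $\ls$ is the depth-graded motivic Lie algebra \cite{B2}. By Theorem \ref{THM:ls} and \cite{B1}, this would give $\h_{g,k}\cong\ls_{g,k}$ in all genera; we do not prove this equality for $g\geq4$. The closest earlier result is that of Felder \cite{F}, who relates two-loop graphs to the Grothendieck--Teichm\"uller Lie algebra in depth two.

\bigskip
{\bf Strategy of proof and organization of the paper.}
\begin{enumerate}
\item Section \ref{sect:complexes} introduces the graph complexes and their relation to higher Hochschild homology.
\item In Section \ref{sect:lowest}, we show that a class of lowest degree is determined by its value on a single sum of trees, for arbitrary coefficients. Marking a vertex is a device from \cite{W}. Similar sums over plane trees occur in Goncharov's work on modular complexes \cite{G1}.
\item Section \ref{sect:plane} contains the main tool. Restriction to plane graphs pairs graph cohomology with $H^*(\M_{0,g+1})$, with polynomial values. Under this pairing, attaching a one-loop graph is adjoint to taking residues (Theorem \ref{thm:adjoint}). Related operations appear in ribbon graph models of the gravity operad \cite{Wa,M}.
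\item In Section \ref{sect:nonvanishing}, we start from top degree classes in each genus and attach loops, proving Theorem \ref{THM:growth}.
\item In Section \ref{sect:ls}, the same residue calculation identifies the sum of trees with a logarithmic form, leading to Theorem \ref{THM:ls}.
\item In Section \ref{sect:moduli}, the functoriality of higher Hochschild homology for arbitrary maps is used to pass to labelled hairs, proving Theorems \ref{THM:main} and \ref{THM:vcd}.
\end{enumerate}

\subsection{Notation}
\begin{itemize}
\item All (co)homology is rational.
\item $\sym_n$ is the symmetric group, and $V^{\sgn}$ is the sign-isotypic part of an $\sym_n$-module $V$.
\item A \emph{flow} on a graph $\Gamma$ is an element of $H_1(\Gamma)$. Elements of $\mathrm{Sym}^kH^1(\Gamma)$ are viewed as polynomial functions of flows.
\item $\Conf_n(X)$ is the space of ordered $n$-tuples of distinct points of $X$.
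\end{itemize}

\section{Graph complexes with local coefficients}\label{sect:complexes}

This section fixes conventions and records some standard reductions, in the generality that we need.

\subsection{The complexes}
For $2g-2+n>0$, a \emph{graph of type $(g,n)$} is a finite connected graph of first Betti number $g$, with $n$ labelled legs, which is \emph{stable}: each vertex has valence at least three, legs included. Legs are not counted as edges. These graphs form a category, whose morphisms are generated by isomorphisms and contractions of non-loop edges.

A \emph{coefficient system} is a contravariant functor $M$ from this category to finite-dimensional vector spaces that inverts all morphisms. For $n=0$, every representation of $\mathrm{Out}(F_g)$ defines one.

\begin{defn}
An element $f$ of $C^e_{g,n}(M)$ assigns to each graph $\Gamma$ with $e$ edges, and each $o\in\det\Q[E(\Gamma)]$, an element $f(\Gamma,o)\in M(\Gamma)$. This is required to be linear in $o$ and compatible with isomorphisms. The differential is
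\[
(\delta f)(\Gamma,o)=\sum_c f(\Gamma/c,o_c),\qquad o=c\wedge o_c,
\]
where $c$ ranges over the non-loop edges and $M(\Gamma/c)$ is identified with $M(\Gamma)$. The cohomology is denoted by $H^*_{g,n}(M)$. The index $n$ is omitted when $n=0$.
\end{defn}

We write $\partial$ for the corresponding sum of contractions on linear combinations of graphs. The group $H^*_{g,n}(M)$ is the compactly supported cohomology of the orbispace of metric graphs of type $(g,n)$. It vanishes above degree $3g-3+n$, the number of edges of a trivalent graph.

\begin{thm}[\cite{CGP}]\label{thm:CGP}
For $g\geq2$, the group $H^j_{g,n}(\Q)$ is dual to $\mathrm{Gr}^W_{6g-6+2n}H^{6g-6+2n-j}(\M_{g,n})$.

For $n\geq3$, the $\sym_n$-module $H^n_{1,n}(\Q)$ is induced from the dihedral group of an $n$-gon with labelled vertices, acting by the sign of its permutation of the edges.
\end{thm}

\subsection{Two reductions}
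A graph without legs is \emph{separable} if it can be disconnected by removing a point. In genus at least two, this includes all graphs with a loop or a bridge. Contraction preserves separability, so the cochains that vanish on separable graphs form a subcomplex $\overline C_g(M)\subset C_g(M)$. For constant coefficients, the next lemma is due to Conant, Gerlits and Vogtmann \cite{CGV}.

\begin{lem}\label{lem:separable}
For $g\geq2$, the inclusion $\overline C_g(M)\subset C_g(M)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Filter the quotient complex by the number of edges that are not bridges. The associated graded differential only contracts bridges. Hence the associated graded complex splits according to the separable graph $\Gamma_0$ obtained by contracting all bridges, and $M$ is constant on each summand.

At a vertex $v$ of $\Gamma_0$, group the half-edges into parts according to the components of $\Gamma_0\setminus\{v\}$. Inserting bridges at $v$ amounts to choosing a family of pairwise compatible splittings of the set of parts into two non-empty subsets. These families form a simplicial complex. Up to a shift, the summand indexed by $\Gamma_0$ is the $\mathrm{Aut}(\Gamma_0)$-invariant part of the tensor product of $M(\Gamma_0)$ with the augmented cochain complexes of these simplicial complexes.

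Some vertex has at least two parts. There, a splitting that isolates one part is compatible with all splittings. The simplicial complex is thus a cone, and the summand is acyclic.
\end{proof}

\begin{lem}\label{lem:forget}
Let $2g-2+n>0$ and let $M$ be a coefficient system of type $(g,n+1)$. There are coefficient systems $M^0,M^1$ of type $(g,n)$ and a spectral sequence
\[
H^p_{g,n}(M^q)\Rightarrow H^{p+q}_{g,n+1}(M).
\]
If $n>0$, then $M^0=0$.
\end{lem}

\begin{proof}
Forgetting the last leg and stabilizing gives a graph $\Gamma$ of type $(g,n)$; filter by its number of edges. The forgotten leg is attached to a vertex of $\Gamma$, to the interior of an edge, or to the interior of a leg. The associated graded differential is therefore the cellular differential computing $M^q(\Gamma):=H^q_c(\Gamma;M)$, where the legs are half-open rays. Contractions are proper homotopy equivalences compatible with $M$, so $M^q$ is a coefficient system. If $n>0$, then $\Gamma$ is connected and non-compact, so $M^0=0$.
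\end{proof}

\subsection{Higher Hochschild homology as coefficients}
For a finite complex $X$, let $\Delta\subset X^n$ be the union of the diagonals and set
\[
K^q_n(X):=H^q(X^n,\Delta)=H^q_c(\Conf_n(X)).
\]
This is a contravariant homotopy functor with respect to \emph{all} maps. It is dual to the higher Hochschild homology of $X$ with coefficients in the functor $\Q\,\mathrm{Inj}(\mathbf n,-)$ on finite sets \cite{PV2,GH}. For a connected graph of positive genus, the cell decomposition of the configuration space of a wedge of circles shows that $K^q_n=0$ unless $q\in\{n-1,n\}$. It also gives $\dim K^q_n\leq(n+g)!$ in genus $g$.

The first part of the following is the spectral sequence of \cite{BCGY}; the second is the splitting used in \cite{TW}.

\begin{prop}\label{prop:leray}
Let $g\geq2$ and $n\geq1$.
\begin{enumerate}
\item There is an $\sym_n$-equivariant spectral sequence $E_2^{p,q}=H^p_g(K^q_n)\Rightarrow H^{p+q}_{g,n}(\Q)$.
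\item Its sign-isotypic part degenerates, giving
\[
H^j_{g,n}(\Q)^{\sgn}\cong H_g^{j-n}(S^n)\oplus H_g^{j-n+1}(S^{n-1}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
A graph of type $(g,n)$ retracts onto its core, a graph of type $(g,0)$. The graphs in which two legs retract to the same point form an acyclic complex, by the argument of Lemma \ref{lem:separable}. Here one contracts the edges outside the core. If a vertex then carries a set $L$ of at least two legs, the nested families of subsets of $L$ of cardinality at least two form a cone with apex $L$.

Hence $H^*_{g,n}(\Q)$ is the compactly supported cohomology of the fibrewise configuration space of the universal graph. The Leray spectral sequence gives (1).

Every point of $\Delta$ is fixed by a transposition, so $K^*_n(X)^{\sgn}=H^*(X^n)^{\sgn}$. For a connected graph, this is $S^n$ in degree $n$ and $S^{n-1}$ in degree $n-1$. Let $\pi$ be the projection from the universal graph. The numbers $\val(v)-2$ add under contraction and have sum $2g-2$. Restricting to the vertices and averaging with these weights therefore retracts the morphism $\Q\to R\pi_*\Q$. Thus $R\pi_*\Q\cong\Q\oplus R^1\pi_*\Q[-1]$, and (2) follows from the K\"unneth formula.
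\end{proof}

\section{The lowest degree}\label{sect:lowest}

Here we show that $H_g^*(M)$ vanishes below degree $2g-1$ and that one explicit chain detects all classes of that degree.

\subsection{Sums of plane trees}
We first orient the set of edges \emph{and legs} of a plane trivalent tree. A branch consisting of a leg $c$ has orientation $c$. A branch consisting of an edge $c$, followed by two branches in their planar order, has orientation $c\wedge B'\wedge B''$, where $B',B''$ are the orientations of those branches. All these elements have odd degree.

The tree is oriented by $B_1\wedge B_2\wedge B_3$, using the three branches at any vertex in cyclic order. This does not depend on the vertex, because
\[
(c\wedge B_3\wedge B_4)\wedge B_1\wedge B_2=(c\wedge B_1\wedge B_2)\wedge B_3\wedge B_4 .
\]
Reversing the cyclic order at one vertex changes the sign.

\begin{nota}
For a cyclic ordering $\sigma$ of $m\geq3$ labels, let $T(\sigma)$ be the sum of the oriented plane trivalent trees whose legs occur in the order $\sigma$.
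\end{nota}

A family indexed by the cyclic orderings of a set satisfies the \emph{shuffle relations} if the sum of its values on $(a,\tau)$ is zero whenever $\tau$ ranges over the shuffles of two non-empty words that partition the labels other than $a$.

\begin{lem}\label{lem:trees}
The complex of trees with $m$ legs has homology only in its top degree $m-3$. Its cycles in that degree are spanned by the $T(\sigma)$, and these satisfy the shuffle relations.
\end{lem}

\begin{proof}
In genus zero, coefficient systems are constant, since the one-vertex tree is terminal. A tree with $m$ rays has $H^1_c$ of dimension $m-1$. By Lemma \ref{lem:forget} and induction, the homology is concentrated in degree $m-3$ and has dimension $(m-2)!$.

The two planar resolutions of a four-valent vertex have orientations $c\wedge B_1\wedge B_2\wedge B_3\wedge B_4$ and $c'\wedge B_2\wedge B_3\wedge B_4\wedge B_1$. Their contractions cancel, so $T(\sigma)$ is a cycle.

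A plane trivalent tree rooted at the leg $a$ defines a Lie monomial in the other labels. By the sign rule above, its coefficient in $T(a,\tau)$ is the coefficient of the word $\tau$ in the expansion of this monomial. These coefficient functionals satisfy the shuffle relations, since Lie elements are primitive. They span the dual of the multilinear part of the free Lie algebra on $m-1$ letters, which has dimension $(m-2)!$.
\end{proof}

\begin{defn}
For $g\geq2$, let $A_g$ be the chain obtained from $T(0,1,\ldots,g)$ by joining the free ends of the legs at one new vertex.
\end{defn}

The terms of $A_g$ are non-separable graphs of genus $g$ with $2g-1$ edges. They all contract onto the graph $\Theta$ with two vertices joined by $g+1$ edges, so a cochain $f$ has a value $f(A_g)\in M(\Theta)$. In $\partial A_g$, only the contractions of the former legs remain, and these give separable graphs. By Lemma \ref{lem:separable}, evaluation of cocycles of $\overline C_g(M)$ on $A_g$ therefore defines a map
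\begin{equation}\label{eq:eval}
H^{2g-1}_g(M)\longrightarrow M(\Theta).
\end{equation}

\subsection{Marking a vertex}
Let $D_g(M)$ be the complex of cochains on pairs $(\Gamma,v)$, with $v$ a vertex of a graph $\Gamma$ of type $(g,0)$, that vanish when $\Gamma\setminus\{v\}$ is disconnected. This is a complex, because disconnectedness of $\Gamma\setminus\{v\}$ persists under contraction.

\begin{lem}\label{lem:marked}
Let $g\geq2$.
\begin{enumerate}
\item The map $\overline C_g(M)\to D_g(M)$ that ignores the marking is injective in cohomology.
\item The complex $D_g(M)$ has a finite increasing filtration whose successive quotients are
\[
C^{*-m}_{\ell,m}(M_m)^{\sgn},\qquad m=3,\ldots,g+1,\quad \ell=g+1-m .
\]
Here $M_m$ is the value of $M$ on the graph obtained by joining the $m$ legs at a new vertex.
\end{enumerate}
\end{lem}

\begin{proof}
The formula $h\mapsto\big(\Gamma\mapsto\sum_v(\val(v)-2)h(\Gamma,v)\big)$ defines a cochain map $D_g(M)\to C_g(M)$. Its composite with the map in (1) is $2g-2$ times the quasi-isomorphism of Lemma \ref{lem:separable}. This proves (1).

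For (2), filter by the subcomplexes of cochains that vanish when $\val(v)>m$. Contracting an edge at $v$ increases $\val(v)$, so only the other edges contribute to the associated graded differential. Removing $v$ gives a graph of type $(g+1-m,m)$ with unordered legs. Since these legs were edges, they contribute the shift and the sign representation.
\end{proof}

\begin{thm}\label{thm:lowest}
For $g\geq2$ and any coefficient system $M$, the group $H^e_g(M)$ vanishes for $e<2g-1$, and the map \eqref{eq:eval} is injective.
\end{thm}

\begin{proof}
We use induction on $g$. We claim that, for $1\leq\ell<g$, $m\geq1$ and arbitrary coefficients, $H^j_{\ell,m}=0$ for $j<2\ell-2+m$. For $\ell\geq2$, this follows from the inductive hypothesis and Lemma \ref{lem:forget}. For $\ell=1$, apply that lemma starting from type $(1,1)$, whose only graph has one edge.

By the claim, the quotients in Lemma \ref{lem:marked} with $\ell\geq1$ have no cohomology below degree $2\ell-2+2m=2g$. In degrees less than $2g$, the cohomology of $D_g(M)$ thus injects into that of the last quotient, for which $\ell=0$ and $m=g+1$. By Lemma \ref{lem:trees}, this is concentrated in degree $2g-1$, where it is detected by the $T(\sigma)$. These chains are permuted transitively by $\sym_{g+1}$, so one of them suffices. Lemma \ref{lem:marked}(1) completes the proof.
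\end{proof}

\section{Plane graphs and residues}\label{sect:plane}

This section constructs the pairing with the cohomology of $\M_{0,g+1}$ and determines how it behaves when a loop is attached.

\subsection{The pairing}
Let $I$ be an ordered set with $g+1\geq3$ elements. A \emph{plane graph} is a stable graph without legs, embedded in the oriented sphere, with faces labelled by $I$. Such a graph has genus $g$ and no non-trivial automorphisms. Let $P(I)$ be the chain complex of plane graphs, with differential $\partial$.

By the ribbon graph decomposition \cite{H,K}, the space $\mathcal R_I$ of metric plane graphs is homeomorphic to $\M_{0,I}\times\R_{>0}^I$. This is an oriented manifold of dimension $3g-3$, and $P(I)$ computes its Borel--Moore homology. Poincar\'e duality gives
\begin{equation}\label{eq:PD}
H_e(P(I))\cong H^{3g-3-e}(\M_{0,I}).
\end{equation}
A permutation $\tau$ of $I$ multiplies the orientation of $\mathcal R_I$ by $\sgn(\tau)$. Taking mirror images corresponds to complex conjugation, which multiplies it by $(-1)^{g-2}$.

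\begin{rem}\label{rem:planesep}
The separable plane graphs form an acyclic subcomplex of $P(I)$. The proof of Lemma \ref{lem:separable} applies, using only splittings into two intervals of the cyclic order at $v$. The parts at $v$ form a non-crossing partition, so one of them is an interval and provides the apex of the cone.
\end{rem}

Numbers $x_a$, for $a\in I$, define a flow on a plane graph: the sum of the oriented boundaries of the faces, with coefficients $x_a$. This identifies $H_1(\Gamma)$ with $\Q^I/\Q(1,\ldots,1)$, compatibly with contractions. The order of $I$ then trivializes $\det H^1(\Gamma)$. Thus $S^k_\eps(\Gamma)$ becomes the space of translation invariant homogeneous polynomials of degree $k$ in $\Q[x_I]:=\Q[x_a: a\in I]$.

\begin{defn}
For $f\in H^e_g(S^k_\eps)$ and $\eta\in H^{3g-3-e}(\M_{0,I})$, let
\[
\langle f,\eta\rangle\in\Q[x_I]
\]
be the value of $f$ on a cycle of plane graphs that corresponds to $\eta$ under \eqref{eq:PD}.
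\end{defn}

Up to sign, this pairing is equivariant for permutations of $I$.

\subsection{Attaching a loop}
A \emph{lollipop} in a graph $\Gamma$ consists of a loop $l$ at a trivalent vertex, together with the third edge $s$ at that vertex. The other end of $s$ is its \emph{foot}. Removing the lollipop leaves a graph $\Gamma'$, which is stable unless the foot is trivalent. We have $H^1(\Gamma)=\Q u\oplus H^1(\Gamma')$, where $u$, defined up to sign, measures the flow through $l$.

\begin{defn}
For $g\geq2$ and $r\geq0$ with $r\equiv\eps\bmod2$, define
\[
\Lambda_r:C^e_g(S^k_\eps)\to C^{e+2}_{g+1}(S^{k+r}_\eps),\qquad
(\Lambda_rf)(\Gamma,o)=\sum u^r f(\Gamma',o').
\]
The sum is over the lollipops for which $\Gamma'$ is stable, and $o=s\wedge l\wedge o'$. If $\eps=1$, the factor $\det H^1(\Gamma')$ is also multiplied by $u$. The parity of $r$ makes the result independent of the sign of $u$.
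\end{defn}

\begin{lem}
The map $\Lambda_r$ commutes with $\delta$.
\end{lem}

\begin{proof}
A contraction creates no trivalent vertex. So each lollipop of $\Gamma/c$ comes from a lollipop $(s,l)$ of $\Gamma$ with $c\neq s$. Fix the latter. If $\Gamma'$ is stable, the sum over $c$ gives the corresponding term of $\Lambda_r\delta f$. Otherwise, only the two other edges at the foot contribute, and their contributions cancel.
\end{proof}

For $|I|\geq4$ and distinct $a,b\in I$, let
\[
\Res_{ab}:H^j(\M_{0,I})\to H^{j-1}(\M_{0,I\setminus b})
\]
be the residue along the divisor on which the points $a$ and $b$ collide. It is surjective: multiply a class pulled back from $\M_{0,I\setminus b}$ by the logarithmic differential of a cross-ratio with a simple zero on this divisor.

Define a chain map $\lambda_{ab}:P_{e+2}(I)\to P_e(I\setminus b)$ as follows. If the face $b$ is the inside of the loop of a lollipop lying in the face $a$, and $\Gamma'$ is stable, it sends $(\Gamma,s\wedge l\wedge o')$ to $(\Gamma',o')$. Otherwise it is zero.

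\begin{lem}\label{lem:residue}
Under \eqref{eq:PD}, the map $\lambda_{ab}$ induces $\pm\Res_{ab}$.
\end{lem}

\begin{proof}
Let $E\to\mathcal R_{I\setminus b}$ be the circle bundle formed by the boundary of the face $a$. The metric plane graphs in which $b$ is the inside of a lollipop lying in $a$ form an open subset $U\subset\mathcal R_I$. The position of the foot and the lengths of $s$ and $l$ give $U\cong E\times\R^2_{>0}$.

On cellular Borel--Moore chains, $\lambda_{ab}$ is restriction to $U$, followed by removal of the factor $\R^2_{>0}$ and proper pushforward along $E\to\mathcal R_{I\setminus b}$. Indeed, this pushforward kills exactly the cells in which the foot lies in the interior of an edge. Under Poincar\'e duality, the composite becomes pullback along $E\to\M_{0,I}$, followed by integration along the fibre.

The residue has the same description, with $E$ replaced by the boundary $E'$ of a tubular neighbourhood of the open divisor. The fundamental groups of $E$ and $E'$ are both the pure mapping class group of a sphere with one boundary component and punctures $I\setminus\{a,b\}$. In both cases, the map to the base corresponds to gluing in a once-punctured disc, and the map to $\M_{0,I}$ to gluing in a twice-punctured disc. All these spaces are aspherical, so the two diagrams are homotopy equivalent.
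\end{proof}

\begin{thm}\label{thm:adjoint}
Let $f\in H^e_g(S^k_\eps)$, $|I|=g+2$ and $\eta\in H^{3g-2-e}(\M_{0,I})$. Then
\[
\langle\Lambda_rf,\eta\rangle=\sum_{a\neq b}\pm(x_a-x_b)^r\,\langle f,\Res_{ab}\eta\rangle ,
\]
where the sum is over ordered pairs and $\langle f,\Res_{ab}\eta\rangle\in\Q[x_{I\setminus b}]$.
\end{thm}

\begin{proof}
In a plane graph, the loop of a lollipop bounds a face $b$, and the lollipop lies in another face $a$. The flow through the loop is $\pm(x_a-x_b)$. The flow on $\Gamma'$ is the one defined by the variables $x_{I\setminus b}$. This gives the formula on chains, with $\lambda_{ab}$ in place of $\Res_{ab}$. Now apply Lemma \ref{lem:residue}.
\end{proof}

\subsection{Polygon forms}
For a cyclic ordering $\sigma=(\sigma_0,\ldots,\sigma_g)$ of $I$, let $\omega(\sigma)\in H^{g-2}(\M_{0,I})$ be the class of the logarithmic form
\[
\frac{(2\pi i)^{2-g}}{(z_{\sigma_0}-z_{\sigma_1})\cdots(z_{\sigma_g}-z_{\sigma_0})}\ \frac{\bigwedge_{a\in I}dz_a}{\mathrm{vol}\,\mathrm{PGL}_2},
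\]
normalized to be $\pm1$ when $|I|=3$. We use the following standard facts (see \cite{BCS} for these forms).
\begin{enumerate}
\item[(P1)] $\Res_{ab}\,\omega(\sigma)$ is $\pm\omega(\sigma\setminus b)$ if $a$ and $b$ are adjacent in $\sigma$, and is zero otherwise.
\item[(P2)] The $\omega(\sigma)$ satisfy the shuffle relations, and $\tau\cdot\omega(\sigma)=\sgn(\tau)\,\omega(\tau\sigma)$ for a permutation $\tau$.
\item[(P3)] For $|I|\geq4$ and fixed $b\neq c$, a class in $H^{g-2}(\M_{0,I})$ is determined by the residues $\Res_{ab}$ with $a\notin\{b,c\}$.
\end{enumerate}
The last is the Leray--Hirsch theorem for $\M_{0,I}\to\M_{0,I\setminus b}$.

\section{Non-vanishing in every degree}\label{sect:nonvanishing}

We now construct classes and detect them by the pairing. Attaching loops to a top degree class of genus $g_0$ gives a class of genus $g$ and degree
\begin{equation}\label{eq:degree}
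e=3g_0-3+2(g-g_0)=2g+g_0-3 .
\end{equation}
As $g_0$ runs from $2$ to $g$, this takes every value from $2g-1$ to $3g-3$.

\subsection{The top degree}

\begin{prop}\label{prop:top}
Let $|I|=g+1\geq3$. Let $F\in\Q[x_I]$ be translation invariant and homogeneous of degree $k\equiv(1+\eps)g\bmod2$. Suppose that $F$ is antisymmetric if $\eps=0$ and symmetric if $\eps=1$. Then there is $f\in H_g^{3g-3}(S^k_\eps)$ with $\langle f,1\rangle=F$.
\end{prop}

\begin{proof}
Choose a trivalent graph $\Gamma$ of genus $g$ with exactly two planar ribbon structures, which are mirror images. For $g=2$, take $\Theta$. For $g\geq3$, any $3$-connected planar trivalent graph has this property, by Whitney's theorem.

One plane structure on $\Gamma$ determines an orientation $o$, coming from $\mathcal R_I$, and an element of $S^k_\eps(\Gamma)$ corresponding to $F$. Assign this element to $(\Gamma,o)$, sum over $\mathrm{Aut}(\Gamma)$, and extend by zero. The resulting cochain $f$ is a cocycle, since it has top degree.

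The polynomial $\langle f,1\rangle$ has one term for each of the $2(g+1)!$ labelled plane structures on $\Gamma$. The chosen one contributes $F$. Relabelling by $\tau$ gives $\sgn(\tau)^{1+\eps}\tau F=F$. Passing to the mirror image negates all flows and multiplies the orientation by $(-1)^g$, so it contributes the factor $(-1)^{k+\eps g+g}=1$. Hence $\langle f,1\rangle=2(g+1)!\,F$, and we rescale $f$.
\end{proof}

\subsection{The order of growth}
Let $\rho^e_g(k)$ be the rank of the linear map $f\mapsto\langle f,-\rangle$ on $H^e_g(S^k_\eps)$.

\begin{prop}\label{prop:step}
Let $g\geq2$ and $N=\binom{g+2}{2}$. If $N(\kappa+1)\leq k$, then
\[
\rho^{e+2}_{g+1}(k)\ \geq\sum_{\substack{0<j\leq\kappa\\ j\equiv k-\eps\bmod2}}\rho^e_g(j).
\]
\end{prop}

\begin{proof}
Take classes $f_j\in H^e_g(S^j_\eps)$, for $j$ as in the sum, such that $\sum_j\Lambda_{k-j}f_j$ pairs to zero with every $\eta$. It suffices to show that $\langle f_j,-\rangle=0$ for each $j$.

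Fix $\eta$. Theorem \ref{thm:adjoint} gives $\sum Q_{ab}=0$, where the sum is over the $N$ unordered pairs and
\begin{equation}\label{eq:Q}
Q_{ab}=\sum_j(x_a-x_b)^{k-j}\big(\pm\langle f_j,\Res_{ab}\eta\rangle\pm\langle f_j,\Res_{ba}\eta\rangle\big).
\end{equation}
Each $Q_{ab}$ is the product of $(x_a-x_b)^{k-\kappa}$ and a polynomial of degree $\kappa$.

We first show that each $Q_{ab}$ is zero. For every other pair $\{c,d\}$, choose a constant vector field $D_{cd}$ with $D_{cd}(x_c-x_d)=0$ and $D_{cd}(x_a-x_b)=1$. Then $D_{cd}^{\kappa+1}$ kills $Q_{cd}$, so the product of these $N-1$ operators kills $Q_{ab}$. On the other hand, each $D_{cd}$ lowers a positive order of vanishing along $x_a=x_b$ by exactly one. Since $(N-1)(\kappa+1)\leq k-\kappa$, this forces $Q_{ab}=0$.

Now suppose that $j$ is maximal with $\langle f_j,-\rangle\neq0$. Since $j>0$ and the pairing is equivariant, some value of this functional involves $x_a$. By the surjectivity of $\Res_{ab}$, we may choose $\eta$ such that $G:=\langle f_j,\Res_{ab}\eta\rangle$ involves $x_a$. Put $G':=\langle f_j,\Res_{ba}\eta\rangle$.

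The exponents in \eqref{eq:Q} differ by at least two, so $G\pm G'$ is divisible by $(x_a-x_b)^2$. As $G'$ does not involve $x_a$, the non-zero polynomial $\partial G/\partial x_a$ is divisible by $x_a-x_b$. This is impossible, because $G$ does not involve $x_b$.
\end{proof}

\begin{thm}\label{thm:growth}
Let $g\geq2$ and $2g-1\leq e\leq3g-3$. For large $k\equiv e+1+\eps g\bmod2$, the dimension of $H^e_g(S^k_\eps)$ lies between two positive multiples of $k^{g-1}$.
\end{thm}

\begin{proof}
The upper bound already holds for the space of cochains. We prove the lower bound for $\rho^e_g(k)$, by induction on $g$.

The translation invariant symmetric polynomials in $g+1$ variables form a polynomial ring on generators of degrees $2,\ldots,g+1$. The antisymmetric ones form a free module of rank one over it. Proposition \ref{prop:top} therefore gives the case $e=3g-3$, which is the only case if $g=2$.

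If $e<3g-3$, the inductive hypothesis applies to $(g-1,e-2)$. Apply Proposition \ref{prop:step} with $\kappa$ as large as allowed. The indices $j$ have the required parity, and the sum of the lower bounds $c\,j^{g-2}$ is at least a positive multiple of $k^{g-1}$.
\end{proof}

\subsection{Classes with few hairs}
The explicit bounds in Theorems \ref{THM:main} and \ref{THM:vcd} come from iterating $\Lambda_2$. Take $\eps=0$ and $I=\{0,\ldots,g\}$.

\begin{prop}\label{prop:explicit}
Let $g\geq 2$ and $2g-1\leq e\leq3g-3$. There are $k\leq\binom{g+1}{2}+3$, a class $f\in H^e_g(S^k)$ and a class $\eta$ such that $\langle f,\eta\rangle$ has degree at least two in $x_0$. If $e=2g-1$, one may take $k=2g+2$.
\end{prop}

\begin{proof}
Define $g_0$ by \eqref{eq:degree} and put $m=g-g_0$. Let $F$ be the Vandermonde determinant in $g_0+1$ variables. If its degree is not congruent to $g_0$ modulo two, multiply it by $\sum_i(x_i-\bar x)^3$, where $\bar x$ is the mean of the variables.

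Let $f_0$ be given by Proposition \ref{prop:top}, and put $f=\Lambda_2^mf_0$. Then
\[
k=\deg F+2m\leq\tbinom{g_0+1}{2}+3+2m\leq\tbinom{g+1}{2}+3 .
\]
For $g_0=2$, we have $\deg F=6$ and $k=2g+2$.

Let $d\geq2$ be the degree of $F$ in one variable, and let $F_d$ be the corresponding leading coefficient. This is antisymmetric in $g_0\geq2$ variables, so it involves each of them. By Theorem \ref{thm:adjoint} and induction, the values of $\langle\Lambda_2^mf_0,-\rangle$ have degree at most $d+2m$ in each variable. At each step, only the terms with $a=0$ can attain this bound for $x_0$. So the coefficient of $x_0^{d+2m}$ in $\langle f,\eta\rangle$ is
\begin{equation}\label{eq:leading}
\sum_{(b_1,\ldots,b_m)}\pm\big(\Res_{0b_1}\cdots\Res_{0b_m}\eta\big)\,F_d\big(x_i: i\neq0,b_1,\ldots,b_m\big),
\end{equation}
where the $b_i$ are distinct and non-zero.

Take $\eta$ to be the pullback of $\omega(0,1,\ldots,m+2)$ to $\M_{0,I}$; note that $m+2\leq g$. We consider only the monomials of \eqref{eq:leading} that contain $x_1$. These come from sequences in which no $b_i$ equals $1$.

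A pulled-back class has zero residue along $z_0=z_b$ when $b$ is a forgotten point. Together with (P1), this forces $b_m=m+2$, then $b_{m-1}=m+1$, and so on. Exactly one sequence contributes, with iterated residue $\pm1$. Hence \eqref{eq:leading} is non-zero.
\end{proof}

\section{The double shuffle equations}\label{sect:ls}

In this section we show that $A_g$ satisfies two families of shuffle relations, one for its legs and one for its faces.

\subsection{The Lie algebra $\ls$}
A polynomial in $g$ variables is \emph{alternal} if, for each $0<p<g$, its sum over the shuffles of the first $p$ variables with the last $g-p$ variables is zero.

For $g\geq2$, the space $\ls_{g,k}$ consists of the translation invariant homogeneous polynomials $\psi(x_0,\ldots,x_g)$ of degree $k$ such that both
\begin{equation}\label{eq:ds}
\psi(0,x_1,\ldots,x_g)\qquad\text{and}\qquad\psi(0,u_1,u_1+u_2,\ldots,u_1+\cdots+u_g)
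\end{equation}
are alternal. The space $\ls_{1,k}$ is spanned by $(x_1-x_0)^k$ if $k\geq2$ is even, and is zero otherwise. Up to an overall sign convention, the linearized Ihara bracket of elements of depths $p$ and $q$, with $g=p+q$, is
\begin{equation}\label{eq:ihara}
\{\psi_1,\psi_2\}=\sum_{\text{cyclic}}\big(\psi_1(x_0,\ldots,x_p)\,\psi_2(x_p,\ldots,x_g)-\psi_2(x_0,\ldots,x_q)\,\psi_1(x_q,\ldots,x_g)\big).
\end{equation}
By theorems of Zagier and Goncharov, $\ls$ is spanned in depths two and three by brackets of elements of depth one. See \cite{G2,IKZ,B2} for these facts.

\subsection{The sum of trees as a logarithmic form}
Placing the new vertex at infinity makes each term of $A_g$ a plane graph, with one face between each pair of consecutive legs. For a cyclic ordering $\sigma$ of $I$, let $A(\sigma)\in P_{2g-1}(I)$ be the chain obtained by labelling the faces in the order $\sigma$. It is a cycle modulo separable graphs. By Remark \ref{rem:planesep} and \eqref{eq:PD}, it defines a class $[A(\sigma)]\in H^{g-2}(\M_{0,I})$.

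\begin{prop}\label{prop:polygon}
One has $[A(\sigma)]=\pm\omega(\sigma)$, with a sign independent of $\sigma$.
\end{prop}

\begin{proof}
For $g=2$, the chain $A(\sigma)$ is the only non-separable plane graph, so it represents $\pm1$. Suppose that $g\geq3$ and fix $a\neq b$.

Define two operators $P(I)\to P(I\setminus b)$, both of which are zero whenever the resulting graph is unstable.
\begin{itemize}
\item If the face $b$ is bounded by a single loop $l$ adjacent to $a$, then $\mu$ sends $(\Gamma,l\wedge o)$ to $(\Gamma\setminus l,o)$. Otherwise $\mu$ is zero.
\item If the face $b$ is bounded by a non-loop edge $c$ and an edge $c'$ adjacent to $a$, then $\beta$ sends $(\Gamma,c\wedge c'\wedge o)$ to $((\Gamma/c)\setminus c',o)$, summed over such choices of $(c,c')$. Otherwise $\beta$ is zero.
\end{itemize}
We claim that
\begin{equation}\label{eq:homotopy}
\mu\partial+\partial\mu=\lambda_{ab}+\beta .
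\end{equation}
Indeed, the face $b$ of $\Gamma/c$ can have one side only if it has one or two sides in $\Gamma$. The two-sided case gives $\beta$. In the one-sided case, let $v$ be the base of the loop. If $\val(v)\geq5$, the terms of $\mu\partial$ cancel those of $\partial\mu$. If $\val(v)=4$, the two other edges at $v$ give opposite terms. If $\val(v)=3$, the remaining edge gives $\lambda_{ab}$.

By \eqref{eq:homotopy} and Lemma \ref{lem:residue}, $\beta$ is a chain map inducing $\pm\Res_{ab}$. It preserves separability, so $\Res_{ab}[A(\sigma)]=\pm[\beta A(\sigma)]$.

In a term of $A(\sigma)$, the face $b$ has two sides exactly when its two legs meet at a vertex of the tree. Removing those legs gives each plane trivalent tree with one fewer leg exactly once, with a uniform sign. Thus $\beta A(\sigma)$ is $\pm A(\sigma\setminus b)$ if $a$ is adjacent to $b$ in $\sigma$, and is zero otherwise.

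Let $c$ be one of the two neighbours of $b$. By induction and (P1), the classes $[A(\sigma)]$ and $\pm\omega(\sigma)$ have the same residues $\Res_{ab}$ for $a\neq c$, for a suitable sign. They are equal by (P3). The sign is independent of $\sigma$ by (P2), since \eqref{eq:PD} twists the action of permutations by $\sgn$.
\end{proof}

\subsection{The embedding}
For a cocycle $f\in\overline C_g^{2g-1}(S^k)$, set
\[
\psi_f(x_0,\ldots,x_g):=f\big(A(0,\ldots,g)\big).
\]
In genus one, let $A_1$ be the graph with one vertex and one loop. We regard an element $\psi_f$ of $\ls_{1,k}$ as a cochain $f$ on this graph.

\begin{prop}\label{prop:bracket}
For such cocycles $f_1,f_2$ of genera $p,q\geq1$, there is a cocycle $f$ of genus $g=p+q$, vanishing on separable graphs, for which $\psi_f$ is given by \eqref{eq:ihara} with $\psi_i=\psi_{f_i}$.
\end{prop}

\begin{proof}
Define a cochain $h$ of degree $2g-2$ by
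\[
h(\Gamma,o)=\sum f_1(\Gamma_1,o_1)\,f_2(\Gamma_2,o_2),\qquad o=o_1\wedge o_2 .
\]
The sum is over the decompositions of $\Gamma$ into graphs of genera $p$ and $q$ meeting in one vertex, each of which is either a single loop or stable and non-separable. Let $h'$ agree with $\delta h$ on separable graphs and vanish elsewhere.

We show that $h'$ is supported on graphs with a bridge. A separable graph without bridges can contribute to $\delta h$ only if it has exactly two blocks. Consider the contractions in one block. If that block is stable, their sum vanishes because $f_1$ and $f_2$ are cocycles. If it is a loop, there are none. Otherwise the common vertex is bivalent in that block; only its two edges contribute, and they cancel.

Contraction creates no bridges, so $\delta h'$ vanishes on non-separable graphs. On separable graphs, it equals $\delta\delta h=0$. Thus $f:=\delta h-h'$ is a cocycle that vanishes on separable graphs, and $\psi_f=h(\partial A(0,\ldots,g))$.

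Contract the leg $c$ between the faces $g$ and $0$ in a term of $A(0,\ldots,g)$. At its vertex in the tree, the orientation is $c\wedge B'\wedge B''$. If $i$ is the third face at that vertex, the two branches become terms of $A(0,\ldots,i)$ and $A(i,\ldots,g)$, with orientations $B'$ and $B''$. Each pair of terms arises once. Since $B'$ and $B''$ have odd degree, the values $i=p$ and $i=q$ give the two terms in \eqref{eq:ihara}. The other legs give the cyclic sum.
\end{proof}

\begin{thm}\label{thm:ls}
The map $f\mapsto\psi_f$ embeds $\h_{g,k}$ in $\ls_{g,k}$. The images form a Lie subalgebra, and the map is an isomorphism for $g\leq3$. For $w\geq3$, one has $\dim\grt_w\leq\sum_{g+k=w}\dim\h_{g,k}$.
\end{thm}

\begin{proof}
The map is injective by Theorem \ref{thm:lowest}. Up to a common sign, the legs of $A(0,\ldots,g)$ carry the flows $u_i=x_i-x_{i-1}$. The shuffle relations of Lemma \ref{lem:trees} thus show that the second polynomial in \eqref{eq:ds} is alternal. By Proposition \ref{prop:polygon},
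\[
\psi_f(x_{\sigma_0},\ldots,x_{\sigma_g})=\pm\langle f,\omega(\sigma)\rangle
\]
with a fixed sign, so the first is alternal by (P2). The image is closed under the bracket by Proposition \ref{prop:bracket}. It contains the elements of depth one, hence all those of depth at most three.

For the last statement, we use Willwacher's theorem \cite{W} that $\grt_w\cong H^{2w}_w(\Q)$. Lemma \ref{lem:marked} gives
\[
\dim\grt_w\leq\sum_{\substack{\ell+m=w+1\\ m\geq3}}\dim H^{2\ell-2+m}_{\ell,m}(\Q)^{\sgn}.
\]
The term $\ell=0$ vanishes by Lemma \ref{lem:trees}. By Theorem \ref{thm:CGP}, the term $\ell=1$ is one if $m$ is odd and zero if $m$ is even; this is $\dim\h_{1,m-1}$. For $\ell\geq2$, Proposition \ref{prop:leray}(2) and Theorem \ref{thm:lowest} identify the group with $H_\ell^{2\ell-1}(S^{m-1})=\h_{\ell,w-\ell}$.
\end{proof}

\section{The top weight cohomology of $\M_{g,n}$}\label{sect:moduli}

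It remains to pass from the classes of Proposition \ref{prop:explicit} to classes with any larger number of labelled legs. The two rows of the spectral sequence of Proposition \ref{prop:leray} are treated separately.

\begin{prop}\label{prop:upper}
Let $f\in H^e_g(S^k)$, and suppose that $\langle f,\eta\rangle$ has degree at least two in $x_0$ for some $\eta$. Then $\dim H^{e+n}_{g,n}(\Q)\geq(n-k)!$ for all $n\geq k$.
\end{prop}

\begin{proof}
Let $Z_n\subset H^e_g(K^n_n)$ be the image of the edge homomorphism from $H^{e+n}_{g,n}(\Q)$. By Proposition \ref{prop:leray}(2), $f$ defines an element of $Z_k$.

Allowing a new point to collide with the point labelled $k$ gives a connecting morphism
\[
\gamma:K^q_n(X)\to K^{q+1}_{n+1}(X).
\]
It is the connecting morphism of the triple $(X^{n+1},\Delta,\Delta')$, where $\Delta'$ is the union of all the other diagonals. In particular, it is natural for all maps. Applied fibrewise to the universal graph, it gives a morphism of Leray spectral sequences. Hence $\gamma(Z_n)\subset Z_{n+1}$.

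Starting from $f$, we can therefore introduce the labels $k+1,\ldots,n$ in any order. This gives $(n-k)!$ elements of $Z_n$, which we show to be linearly independent.

Let $Y$ be a disjoint union of oriented circles indexed by $I$. For a plane graph $\Gamma$, the boundaries of the faces give a map $Y\to\Gamma$, compatible up to homotopy with contractions. Pulling back along these maps, and evaluating on the cycle corresponding to $\eta$, gives linear maps
\[
\phi:H^e_g(K^n_n)\to K^n_n(Y)
\]
that commute with $\gamma$ and with relabelling of the points. The target has a basis, defined up to signs, indexed by the components of $\Conf_n(Y)$. A component is a distribution of the labels into cyclic words, one on each circle.

For $n=k$, the element $\phi(f)$ is the polynomial $\langle f,\eta\rangle$, viewed in $\mathrm{Sym}^kH^1(Y)=K^k_k(Y)^{\sgn}$. A monomial $\prod x_a^{d_a}$ has non-zero coefficient exactly on the components with $d_a$ points on each circle $a$. By hypothesis, $\phi(f)$ thus has non-zero coefficient on a component $w$ in which the point $k$ shares its circle with another point.

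On such components, $\gamma$ is a signed sum of the two insertions of the new label, immediately before and immediately after $k$. For an ordering $\nu$ of the new labels, let $w_\nu$ be obtained from $w$ by inserting the word $\nu$ immediately after $k$. Deleting the new labels recovers $w$. Moreover, $w_\nu$ arises from $w$ only by inserting every label after $k$, in the order opposite to $\nu$.

The coefficients of the $w_\nu$ in the images of our $(n-k)!$ elements therefore form a non-zero multiple of a signed permutation matrix. This proves their independence.
\end{proof}

\begin{thm}\label{thm:vcd}
For $g\geq2$ and $n\geq2g+3$,
\[
\dim\mathrm{Gr}^W_{6g-6+2n}H^{4g-4+n}(\M_{g,n})=\dim H^{2g-2+n}_{g,n}(\Q)\geq\frac{(n-2)!}{(2g+1)!}.
\]
\end{thm}

\begin{proof}
The equality is Theorem \ref{thm:CGP}. By Proposition \ref{prop:leray} and Theorem \ref{thm:lowest},
\[
H^{2g-2+n}_{g,n}(\Q)\cong H^{2g-1}_g(K_n^{n-1}).
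\]
For $n=2g+3$, the sign-isotypic part is $H_g^{2g-1}(S^{2g+2})$, which is non-zero by Proposition \ref{prop:explicit}.

The complement of $\Conf_{n+1}(\Gamma)$ in $\Conf_n(\Gamma)\times\Gamma$ is a disjoint union of $n$ copies of $\Conf_n(\Gamma)$. This gives an exact sequence of coefficient systems
\[
K_n^{n-1}\longrightarrow(K_n^{n-1})^{\oplus n}\longrightarrow K^n_{n+1},
\]
in which the first map is the diagonal. Hence $(K_n^{n-1})^{\oplus(n-1)}$ embeds in $K^n_{n+1}$.

The functor $H_g^{2g-1}(-)$ is left exact, because $H_g^{2g-2}(-)=0$ by Theorem \ref{thm:lowest}. Passing from $n$ to $n+1$ therefore multiplies the dimension by at least $n-1$, and the bound follows.
\end{proof}

\begin{thm}\label{thm:main}
Let $g\geq2$ and $n\geq n_0=\binom{g+1}{2}+4$. The group $\mathrm{Gr}^W_{6g-6+2n}H^i(\M_{g,n})$ is non-zero if and only if $3g-3+n\leq i\leq4g-4+n$. In this range, its dimension lies between $(n-n_0)!$ and $c_g\,(n+g)!$.
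\end{thm}

\begin{proof}
By Theorem \ref{thm:CGP}, the statement concerns $H^j_{g,n}(\Q)$ and the range $2g-2+n\leq j\leq3g-3+n$. Proposition \ref{prop:leray} and Theorem \ref{thm:lowest} give the vanishing outside this range. The upper bound follows from $\dim K^q_n\leq(n+g)!$, since there are finitely many graphs of type $(g,0)$.

For $j=2g-2+n$, the lower bound follows from Theorem \ref{thm:vcd}, as $n_0\geq2g+3$. Every other $j$ in the range is $e+n$ with $2g-1\leq e\leq3g-3$, and the lower bound follows from Propositions \ref{prop:explicit} and \ref{prop:upper}.
\end{proof}

\end{document}
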